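\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\V}{\mathrm{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\IV}{\mathrm{IV}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Euclidean asymptotic cones]{On manifolds with nonnegative Ricci curvature and a Euclidean asymptotic cone}
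\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two splitting theorems for open manifolds $M$ of arbitrary dimension with nonnegative Ricci curvature. If the Euclidean plane is the only asymptotic cone of $M$, then $M$ is isometric to $\R^2\times N$ with $N$ closed. If $M$ is at finite Gromov--Hausdorff distance from $\R^3$, then $M$ is isometric to $\R^3\times N$ with $N$ closed. Nothing is assumed about volume growth, curvature decay or covering spaces, and each statement fails for the next Euclidean space. We also prove that the asymptotic cone of $M$ is unique if all asymptotic cones are cones over circles, or if they are all merely close to one such cone of angle different from $\pi$.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $M$ is an open (complete and noncompact) $n$-manifold with $\Ric\geq0$, and $p\in M$. An asymptotic cone of $M$ is a pointed Gromov--Hausdorff limit of $(R_i^{-1}M,p)$ with $R_i\to\infty$. If $M=\R^k\times N$ with $N$ closed, then $\R^k$ is the only asymptotic cone. The converse holds for $k=1$ by the Cheeger--Gromoll splitting theorem \cite{CG} (see \cite[Proposition 3.3]{Ye}), and for $k=n$ by Colding's volume convergence \cite{Co}. For the other values of $k$ the rescaled manifolds collapse, and a line in the cone need not come from a line in $M$.

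In this paper we determine all $k$ for which the converse holds.

Our starting point is the following result of Ye. Put
$$\IV(M)=\inf\Big\{s>0\ \Big|\ \liminf_{R\to\infty}R^{-s}\V(B_R(p))=0\Big\},$$
and call $M$ \emph{$k$-Euclidean at infinity} if each of its asymptotic cones has an $\R^k$ factor.

\begin{thm}[{\cite[Theorems B and C]{Ye}}]\label{ye}
Let $M$ be an open manifold with $\Ric\geq0$.

(1) If $M$ is $k$-Euclidean at infinity, then either $\R^k$ is its only asymptotic cone, or $\IV(M)\geq k+1$. In the first case $\V(B_R(p))=R^{k+o(1)}$.

(2) If $\IV(M)<2$ and $M$ has a nonconstant harmonic function of linear growth, then $M\cong\R\times N$ with $N$ closed.
\end{thm}

Part (2) rests on the case $k=1$ of the converse above. Other rigidity theorems of this kind use hypotheses on the universal cover or the fundamental group \cite{Ye,PY,HH2}. Our first main result needs no such hypothesis.

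\begin{mainthm}\label{A}
Let $M$ be an open manifold with $\Ric\geq0$. If $\R^2$ is the only asymptotic cone of $M$, then $M\cong\R^2\times N$ for a closed manifold $N$.

More generally, if $\R^2$ is one of the asymptotic cones of $M$, then either $M\cong\R^2\times N$ with $N$ closed, or some asymptotic cone is $\R^2\times K$ with $K$ compact and not a point.
\end{mainthm}

The second alternative cannot occur if all asymptotic cones are metric cones, or if $M$ is quasi-isometric to the plane. For such manifolds, convergence to $\R^2$ along a single sequence of scales gives the splitting. Together with Theorem \ref{ye}(1), Theorem \ref{A} also gives:

\begin{cor}\label{cor3}
If $M$ is $2$-Euclidean at infinity and $\IV(M)<3$, then $M\cong\R^2\times N$ with $N$ closed.
\end{cor}

The mechanism behind Theorem \ref{A} also yields uniqueness of asymptotic cones. For $0<\beta\leq1$, let $C_\beta$ be the flat cone of angle $2\pi\beta$, based at its vertex:
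$$dr^2+\beta^2r^2d\theta^2,\qquad \theta\in\R/2\pi\Z .$$
Thus $C_1=\R^2$. We fix a distance $d_{pGH}$ inducing pointed Gromov--Hausdorff convergence.

\begin{mainthm}\label{B}
Let $M$ be an open $n$-manifold with $\Ric\geq0$. For each $\beta\in(0,1]\setminus\{\frac12\}$ there is $\epsilon(n,\beta)>0$ such that $M$ has a unique asymptotic cone, and this cone is some $C_{\beta'}$, under either of the following conditions:

(1) every asymptotic cone of $M$ is within $\epsilon(n,\beta)$ of $C_\beta$;

(2) every asymptotic cone of $M$ is isometric to a cone over a circle.
\end{mainthm}

In (1) no cone structure is assumed, and the asymptotic cones are not assumed to be two-dimensional. For cones of higher dimension, uniqueness fails even with Euclidean volume growth \cite{CC,CN}. It holds for Ricci-flat manifolds with Euclidean volume growth and a smooth cross section \cite{CT,CM}. Bru\`e and Deng \cite{BD} study the topology of collapsed spaces that are themselves two-dimensional. Here only the limits at infinity are close to being two-dimensional, and the problem is to control an error that accumulates over infinitely many scales.

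Here is the idea. Since $M$ collapses at infinity, the Bishop--Gromov ratio does not stop the cone angle from creeping upward, and no rate of convergence is given. We replace that ratio by an integer. The end of $M$ winds around a circle, so it carries multivalued harmonic functions $Z$ with monodromy $e^{2\pi i\kappa}$, as in the Aharonov--Bohm effect. The function $|\nabla Z|^2$ is single-valued and subharmonic. On $C_\beta$ the model functions are
$$r^{|\nu|/\beta}e^{i\nu\theta},\qquad \nu\in\kappa+\Z,$$
and the gradient decays exactly when $|\nu|<\beta$. By the maximum principle, a gradient that decays at one scale cannot grow at any smaller scale. So the number of decaying modes cannot increase with the scale. Letting $\kappa$ vary shows that the angle cannot increase either. For angle $2\pi$, the limit $\kappa\to0$ produces a splitting function.

For $k\geq3$ the end does not wind, and we argue differently. We first remove the error term from Theorem \ref{ye}(1) when the Euclidean factor comes from harmonic functions.

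\begin{mainthm}\label{C}
Let $M$ be an open manifold with $\Ric\geq0$ and $\IV(M)<k+1$. If the harmonic functions of linear growth on $M$ form a space of dimension at least $k+1$, then $R^{-k}\V(B_R(p))$ converges to a positive finite limit as $R\to\infty$.
\end{mainthm}

This leads to our second splitting theorem.

\begin{mainthm}\label{D}
Let $M$ be an open manifold with $\Ric\geq0$. If the Gromov--Hausdorff distance between $M$ and $\R^3$ is finite, then $M\cong\R^3\times N$ for a closed manifold $N$.
\end{mainthm}

Both splitting theorems are optimal. For $k\geq3$, consider the Ricci-flat Schwarzschild metric on $\R^2\times S^{k-1}$:
$$U\,d\tau^2+U^{-1}d\rho^2+\rho^2g_{S^{k-1}},\qquad U=1-\rho^{2-k},\quad \rho\geq1 .$$
Its curvature is nonzero and decays at infinity, so it contains no line. The projection to $\R^k$ changes distances on $\{\rho\leq R\}$ by at most $C+2\int_1^R(U^{-1/2}-1)\,d\rho$. Hence its only asymptotic cone is $\R^k$, and for $k\geq4$ it is at finite distance from $\R^k$. The case $k=3$ also shows that the bound in Corollary \ref{cor3} is sharp. Taking products with flat tori, we obtain the complete answer.

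\begin{cor}
Let $1\leq k\leq n$. Among open $n$-manifolds with $\Ric\geq0$:

(1) having $\R^k$ as the only asymptotic cone forces a splitting $\R^k\times N$ if and only if $k\leq2$ or $k=n$;

(2) being at finite Gromov--Hausdorff distance from $\R^k$ forces such a splitting if and only if $k\leq3$ or $k=n$.
\end{cor}

Our method does not reach the angle $\pi$ in Theorem \ref{B}(1). At that angle two modes cross the threshold at the same value of $\kappa$, in opposite directions, and the count does not jump. For this reason we leave the following question open.

\begin{quest}
Suppose that $\Ric\geq0$ and $M$ is quasi-isometric to $\R^2$. Is the asymptotic cone of $M$ unique?
\end{quest}

Section \ref{twist} develops the counting argument. Theorems \ref{A} and \ref{B} are proved in Sections \ref{secA} and \ref{secB}, in fact for all noncompact $\RCD(0,n)$ spaces. Theorems \ref{C} and \ref{D} are proved in Section \ref{secC}.

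\tableofcontents

\section{Twisted harmonic functions}\label{twist}

In Sections \ref{twist}--\ref{secB}, a \emph{space} is a pointed noncompact $\RCD(0,n)$ space $(X,d,\m,p)$. This class contains $M$ and its asymptotic cones with their renormalized limit measures. We write $r=d(p,\cdot)$ and $B_s=B_s(p)$, and $s^{-1}X$ for the rescaled space. Convergence is in the pointed measured sense, with $\m(B_1)=1$. We pass to subsequences freely.

We use the following known facts. Subharmonicity is meant in the weak sense, for functions in $H^{1,2}_{loc}$.

\begin{itemize}
\item[(F1)] A harmonic function $f$ on $B_{2\rho}(x)$ satisfies $|\nabla f|\leq C(n)\rho^{-1}\sup|f|$ on $B_\rho(x)$. Moreover $\Delta|\nabla f|^2\geq2|\mathrm{Hess}f|^2$ \cite{Ji,ZZ,Gi2}.

\item[(F2)] Nonnegative subharmonic functions satisfy the mean value inequality, and nonnegative superharmonic functions satisfy the weak Harnack inequality. In particular the weak and strong maximum principles hold. Suppose that for every boundary point $x$ of a domain $D$ and every $\rho\leq\rho_0$, the set $B_\rho(x)\setminus D$ contains a ball of radius $\rho/2$. Then bounded solutions of the Dirichlet problem with Lipschitz data have a uniform modulus of continuity at $\partial D$. This estimate is local. See \cite{BB}.

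\item[(F3)] On converging spaces, locally uniformly bounded harmonic functions subconverge to a harmonic function, locally uniformly and strongly in $H^{1,2}_{loc}$. The norms of their gradients converge strongly in $L^2_{loc}$ \cite{AH1,AH2}. By this convergence theory and the Caccioppoli inequality, an $L^2_{loc}$ limit of locally uniformly bounded subharmonic functions is subharmonic.

\item[(F4)] The kernel $H$ of the heat semigroup $P_t$ satisfies \cite{JLZ}
$$\frac{e^{-d(x,y)^2/3t}}{C\,\m(B_{\sqrt t}(x))}\leq H(x,y,t),\qquad H+\sqrt t\,|\nabla H|\leq\frac{Ce^{-d(x,y)^2/5t}}{\m(B_{\sqrt t}(x))},$$
with $C=C(n)$. If $w$ is superharmonic, and bounded or Lipschitz, then $P_tw\leq w$.

\item[(F5)] If $X$ contains a line, or has a harmonic function with $|\nabla f|\equiv1$, then $X\cong\R\times X'$, where $X'$ is a point or an $\RCD(0,n-1)$ space \cite{Gi,ABS}. There is also a local version \cite{BNS}, with an absolute constant $c_0\in(0,1)$. If $f_1,f_2$ are harmonic on $B_\rho(x)$ and have orthonormal gradients, then $(f_1,f_2)$ is the first component of an isometry from $B_{c_0\rho}(x)$ onto a ball in a product $\R^2\times W$.
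\end{itemize}

\begin{lem}\label{measure}
If $(C_\beta,\m)$ is a space, then $\m$ is a constant multiple of area.
\end{lem}

\begin{proof}
Consider a complete straight line in $C_\beta$, that is, a local geodesic defined on $\R$, which misses the vertex. Let $s$ be small compared with its distance to the vertex. The Brunn--Minkowski inequality \cite{St}, applied to nearby discs of radius $s$, shows that $x\mapsto\m(B_s(x))^{1/n}$ is concave along the line. Being positive, this function is constant along the line. Using two transverse families of such lines, we see that $\m(B_s(x))$ is locally independent of $x$ for all small $s$. So $\m$ is a multiple of area away from the vertex. Finally, $\m$ has no atoms.
\end{proof}

Fix $\beta_0\in(0,1]$. The constants $\delta$ and $\Lambda$ in the next definition are chosen just after it, and depend only on $n$ and $\beta_0$.

\begin{defn}
Let $0\leq a<b\leq\infty$. An \emph{angle function of range $(a,b)$} on $X$ is a map $\Theta:\{a<r<b\}\to\R/2\pi\Z$, with local Lipschitz constant at most $\Lambda/r$, such that for every $s\in(a,b)$:

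(1) $\Theta(\{r=s\})$ is $\delta$-dense;

(2) for some $\beta\in[\beta_0,1]$, the map $(r,\Theta)$ into $C_\beta$ changes distances by at most $\delta s$ on $\{s/4<r<4s\}\cap\{a<r<b\}$.
\end{defn}

This notion is preserved by rescaling, and by limits (Arzel\`a--Ascoli). We take $\delta$ so small that an angle function of range $(0,\infty)$ has the following properties.

\begin{itemize}
\item[(P1)] $\Theta$ has degree one on some loop in $X\setminus\{p\}$. For every $s>0$, any two points of $\{r>2s\}$ can be joined in $\{r>s\}$.
\item[(P2)] For $x\neq p$, $\Theta$ has a real-valued lift on $B_{\beta_0r(x)/4}(x)$. This ball contains no isometric copy of a Euclidean $3$-cube of side $c_0\beta_0r(x)/16$.
\end{itemize}

For (P1), use (1) to find chains of points that go around a sphere $\{r=s\}$, or move outward, in small steps. By (2), consecutive points are joined by short geodesics, along which $r$ and $\Theta$ vary little. For (P2), note that $(r,\Theta)$ maps the ball into a convex flat disc with distortion at most $\delta r(x)$.

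\begin{lem}\label{angle}
There are $\Lambda$ and $\epsilon_0>0$, depending only on $n$ and $\beta_0$, with the following property. Suppose that for each $s\in(a,b)$ there is $\beta\in[\beta_0,1]$ with $d_{pGH}(s^{-1}X,C_\beta)\leq\epsilon_0$. Then $X$ has an angle function of range $(a,b)$.
\end{lem}

\begin{proof}
Choose $\eta\ll\delta$ and then $\epsilon_0\ll\eta$. Fix $s_0\in(a,b)$, and consider the numbers $s_j=2^js_0$ lying in $(a,b)$. On $A_j=\{s_j/100<r<100s_j\}$, take the angular coordinate of a Gromov--Hausdorff approximation to a cone $C_{\beta_j}$. Regard it as a map to the unit circle, average it with a Lipschitz partition of unity at scale $\eta s_j$, and project back to the circle. We obtain a map $\Theta_j$ with Lipschitz constant at most $C(n,\beta_0,\eta)/s_j$. It satisfies (1) and (2) on $A_j$ with an error that tends to $0$ with $\eta$.

An isometry between annuli in two flat cones which preserves $r$ acts on $\theta$ by an element of $O(2)$. By compactness, on $A_j\cap A_{j+1}$ the map $\Theta_{j+1}$ is therefore uniformly close to $g_j\circ\Theta_j$ for some $g_j\in O(2)$, with an error that again tends to $0$ with $\eta$. Starting from $j=0$, change the maps $\Theta_j$ by elements of $O(2)$ so that every $g_j$ is the identity. Then interpolate between consecutive maps with cutoff functions of $r/s_j$. The conditions at a given scale involve a bounded number of indices, so the errors do not accumulate.
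\end{proof}

Let $\Theta$ be an angle function of range $(a,b)$, and let $\kappa\in\R$. A \emph{$\kappa$-function} is an expression $Z=e^{i\kappa\theta}f$, where $f$ is a complex-valued function and $\theta$ runs over the local real lifts of $\Theta$. Equivalently, it is a section of a flat Hermitian line bundle. It is \emph{$\kappa$-harmonic} if its branches are harmonic. For $\kappa\in\Z$ these are ordinary harmonic functions. Convergence of $\kappa_i$-functions, with $\kappa_i\to\kappa$, means convergence of the factors $f$.

The functions $|Z|$ and $|\nabla Z|^2=|\nabla\mathrm{Re}Z|^2+|\nabla\mathrm{Im}Z|^2$ are single-valued. If $Z$ is $\kappa$-harmonic, both are subharmonic. Put
$$g_Z(s,t)=\esssup_{\{s<r<t\}}|\nabla Z| .$$
Suppose that $\kappa_i$-harmonic functions $Z_i$ converge locally uniformly to $Z$ on $\{s<r<t\}$. Then, for $s<s'<t'<t$,
\begin{equation}\label{semi}
\limsup_{i\to\infty} g_{Z_i}(s',t')\leq g_Z(s,t)\leq\liminf_{i\to\infty} g_{Z_i}(s,t).
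\end{equation}
The second inequality follows from (F3). For the first, the subharmonic functions $(|\nabla Z_i|^2-g_Z(s,t)^2)_+$ tend to $0$ in $L^1_{loc}$ by (F3), hence in $L^\infty_{loc}$ by (F2).

\begin{lem}\label{vertex}
Let $\Theta$ have range $(0,\infty)$, and let $\kappa\notin\Z$. A bounded $\kappa$-harmonic function on a punctured neighborhood of $p$ tends to $0$ at $p$.
\end{lem}

\begin{proof}
Let $\lambda=\limsup_{x\to p}|Z(x)|$, and choose $x_j\to p$ with $|Z(x_j)|\to\lambda$. Rescale by $r(x_j)$ and take a limit. We get a $\kappa$-harmonic function $Z_\infty$ on a punctured space, whose modulus attains its maximum $\lambda$. By (P1) the punctured space is connected, so $|Z_\infty|\equiv\lambda$. Since $\Delta|Z_\infty|^2=2|\nabla Z_\infty|^2$, the branches are constant. Continuation along a loop of degree one multiplies them by $e^{2\pi i\kappa}\neq1$. Hence $\lambda=0$.
\end{proof}

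\begin{defn}
Let $a<u\leq b$. A $\kappa$-harmonic function $Z$ on $\{a<r<u\}$ is \emph{admissible on $B_u$} if $|Z|$, extended by zero to $\{r\leq a\}$, is subharmonic on $B_u$. Let $V$ be a finite-dimensional complex vector space of such functions.

(1) $V$ is \emph{strict} if there are $a<s<t<u<\infty$ with $g_Z(t,u)<g_Z(s,t)$ for all $Z\in V\setminus\{0\}$.

(2) $V$ is \emph{monotone} if $g_Z(\sigma,u)=g_Z(\sigma,\tau)$ for all $Z\in V$ and all $a<\sigma<\tau<u$. When $u=\infty$ we call it \emph{globally monotone}.
\end{defn}

\begin{lem}\label{model}
Let $C_\beta$ carry an angle function of range $(0,\infty)$, and let $\kappa\notin\Z$. There is a strict space of dimension $\#\{\nu\in\kappa+\Z\mid|\nu|<\beta\}$. Every globally monotone space has dimension at most $\#\{\nu\in\kappa+\Z\mid|\nu|\leq\beta\}$.
\end{lem}

\begin{proof}
By (P1), after a reflection $\Theta$ is homotopic to the coordinate $\theta$. By Lemma \ref{measure}, the Laplacian is the usual one. The functions $r^{|\nu|/\beta}e^{i\nu\theta}$ with $|\nu|<\beta$ span a space of admissible functions whose gradients tend to $0$ at infinity. It is strict with $s=1$, $t$ large and $u=2t$.

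An element of a globally monotone space is bounded near the vertex and grows at most linearly. By Fourier expansion in $\theta$, it is a combination of the functions $r^{|\nu|/\beta}e^{i\nu\theta}$ with $|\nu|\leq\beta$.
\end{proof}

The next three lemmas carry information from a large scale to any smaller scale. First, strictness is an open condition.

\begin{lem}\label{open}
Let $(X_i,\Theta_i)\to(Y,\Theta)$, where the ranges $(a_i,b_i)$ tend to $(0,\infty)$, and let $\kappa_i\to\kappa\notin\Z$. Suppose that $Y$ has an $\ell$-dimensional strict space for $\kappa$. Then for large $i$, $X_i$ has an $\ell$-dimensional strict space for $\kappa_i$, with parameters independent of $i$.
\end{lem}

\begin{proof}
Let $V$ be strict on $Y$ with parameters $s,t,u$. Choose $t<t'<u'<u_1<u_2<u$, and put
$$D_i=\{x\in X_i\mid d(x,X_i\setminus B_{u_2})>u_2-u_1\}.$$
Then $B_{u_1}\subset D_i\subset B_{u_2}$. The complement of $D_i$ is a union of closed balls of radius $u_2-u_1$, so $D_i$ satisfies the boundary condition in (F2) uniformly in $i$.

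Let $Z=e^{i\kappa\theta}f$ belong to a fixed basis of $V$. Let $\chi$ be a Lipschitz cutoff on $Y$, supported in $\{t<r<u\}$ and equal to $1$ near $\{u_1\leq r\leq u_2\}$. Choose uniformly Lipschitz functions $f_i$ on $X_i$, supported in $\{t<r<u\}$ and converging uniformly to $\chi f$.

Let $Z_i$ minimize $\int|\nabla Z_i|^2$ among the $\kappa_i$-functions which have the same Sobolev boundary values as $e^{i\kappa_i\theta}f_i$ on $D_i\cap\{r>a_i\}$. Outside this set, put $Z_i=e^{i\kappa_i\theta}f_i$. The minimizer exists and is unique, by $|\nabla|Z_i||\leq|\nabla Z_i|$ and the Poincar\'e inequality. Extend $Z\mapsto Z_i$ linearly to $V$.

Each $Z_i$ is $\kappa_i$-harmonic on $D_i\cap\{r>a_i\}$. Its modulus is subharmonic there, with zero Sobolev boundary values on $\{r=a_i\}$. So the extension of $|Z_i|$ by zero is subharmonic on $D_i$. Thus $Z_i$ is admissible on $B_{u_1}$, and is uniformly bounded by the maximum principle.

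By (F1) and (F2), any subsequence has a further subsequence along which $Z_i$ converges locally uniformly, away from $p$, to some $Z_\infty$. We may also assume that the sets $X_i\setminus D_i$ converge to a closed set $Y\setminus D$. Then $Z_\infty$ is $\kappa$-harmonic on $D\setminus\{p\}$, and equals $Z$ on $\partial D\subset\{u_1\leq r\leq u_2\}$. The subharmonic function $|Z_\infty-Z|$ tends to $0$ at $p$ by Lemma \ref{vertex}. Hence $Z_\infty=Z$ on $D\setminus\{p\}$. So $Z_i\to Z$ locally uniformly on $\{0<r<u_1\}$.

By \eqref{semi},
$$\limsup_{i\to\infty} g_{Z_i}(t',u')\leq g_Z(t,u)<g_Z(s,t)\leq\liminf_{i\to\infty} g_{Z_i}(s,t')$$
for $Z\neq0$. The same holds if $Z$ is replaced by a convergent sequence in the unit sphere of $V$. By compactness of that sphere, for large $i$ we have $g_{Z_i}(t',u')<g_{Z_i}(s,t')$ for all $Z\neq0$. In particular $Z\mapsto Z_i|_{B_{u'}}$ is injective, and its image is strict.
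\end{proof}

The next lemma is the main point. It has no error term, however many scales lie between $a$ and $s$.

\begin{lem}\label{max}
If $V$ is strict with parameters $s,t,u$, then its restriction to $B_s$ is monotone and has the same dimension.
\end{lem}

\begin{proof}
Let $Z\in V\setminus\{0\}$ and $a<\sigma<\tau<s$. The maximum principle for $|\nabla Z|^2$ gives
$$g_Z(t,u)<g_Z(s,t)\leq g_Z(\tau,t)\leq\max\{g_Z(\sigma,\tau),\,g_Z(t,u)\}.$$
So the maximum on the right is $g_Z(\sigma,\tau)$. Therefore $g_Z(\sigma,u)=g_Z(\sigma,\tau)>0$.
\end{proof}

Finally, monotonicity is a closed condition.

\begin{lem}\label{closed}
Let $(X_i,\Theta_i)\to(X,\Theta)$, where the ranges $(a_i,b_i)$ tend to $(a,\infty)$ with $0\leq a<\infty$. Let $\kappa_i\to\kappa\in\R$ and $u_i\to\infty$. If each $X_i$ has an $\ell$-dimensional monotone space $V_i$ for $\kappa_i$ on $B_{u_i}$, then $X$ has an $\ell$-dimensional globally monotone space for $\kappa$.
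\end{lem}

\begin{proof}
Put $\rho=a+1$. If $Z\in V_i$ vanishes on $B_{8\rho}$, then $\nabla Z=0$ by monotonicity, and so $Z=0$. Thus $V_i$ has a basis which is orthonormal in $L^2(B_{8\rho})$.

For a member $Z$ of this basis, the mean value inequality gives $|Z|\leq C$ on $B_{4\rho}$. By (F1), $g_Z(\rho,2\rho)\leq C$. Monotonicity gives $g_Z(\rho,u_i)\leq C$, and hence $|Z|\leq C(1+r)$ on $B_{u_i}$. So the bases converge locally uniformly on $\{r>a\}$ to $\kappa$-harmonic functions. Metric spheres have measure zero and the functions are locally uniformly bounded, so the limits are still orthonormal. By (F3), their span consists of admissible functions.

Let $Z=\lim Z_i$ be in this span, and let $a<\sigma<\sigma'<\tau'<\tau$. By \eqref{semi},
$$g_Z(\tau,\infty)\leq\liminf_{i\to\infty} g_{Z_i}(\sigma',u_i)=\liminf_{i\to\infty} g_{Z_i}(\sigma',\tau')\leq g_Z(\sigma,\tau).$$
This is global monotonicity.
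\end{proof}

\section{Proof of Theorem \ref{A}}\label{secA}

We deduce Theorem \ref{A} from the following statement. It says that an almost exact plane at one scale gives an almost exact splitting at every smaller scale, as long as the space stays roughly planar in between.

\begin{thm}\label{stab}
There is $\epsilon_1=\epsilon_1(n)>0$ with the following property. Let $X_i$ be spaces and $R_i\to\infty$. Suppose that
$$d_{pGH}(s^{-1}X_i,\R^2)\leq\epsilon_1\ \text{ for }1\leq s\leq R_i,\qquad R_i^{-1}X_i\to\R^2 .$$
Then every limit of $X_i$ is isometric to $\R^2\times K$ with $K$ compact.
\end{thm}

On a parabolic manifold with $\Ric\geq 0$, a harmonic function of linear growth is affine, because $|\nabla f|^2$ is bounded and subharmonic; compare Li--Tam \cite{LT}. We do not know parabolicity in advance. In its place we use a standard lower bound of Green function type.

\begin{lem}\label{green}
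Let $w\geq0$ be a bounded superharmonic function on a space, not identically zero. There is $c>0$ such that, for all large $R$,
$$\essinf_{B_R}w\geq c\min\{1,\,R^2/\m(B_R)\}.$$
\end{lem}

\begin{proof}
Put $h=w-P_1w\geq0$. If $h=0$, then $w=P_jw$ for all $j\in\mathbb N$, and $w$ is constant by the gradient bound in (F4). Otherwise, on $B_R$ we have
$$w\geq\sum_{R^2\leq j\leq2R^2}P_jh\geq\frac{c(n)R^2}{\m(B_R)}\int_{B_R}h\,d\m .\qedhere$$
\end{proof}

\begin{prop}\label{split}
If $\epsilon_1(n)$ is small, the following holds. Let $X$ be a space with $d_{pGH}(s^{-1}X,\R^2)\leq\epsilon_1$ for all $s\geq1$. Suppose that $X$ has a two-dimensional globally monotone space $V$ of ordinary harmonic functions on $\{r>1\}$. Then $X\cong\R^2\times K$ with $K$ compact.
\end{prop}

\begin{proof}
By Lemma \ref{measure} and compactness, $\m(B_{2s})/\m(B_s)$ is close to $4$ for all $s\geq1$. So we may assume
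\begin{equation}\label{growth}
cs^{7/4}\leq\m(B_s)\leq Cs^{9/4}\qquad(s\geq1).
\end{equation}
By Lemma \ref{green}, for a bounded superharmonic $w\geq0$ on $X$,
\begin{equation}\label{vanish}
\essinf_{B_R}w=o(R^{-1/4})\quad\Longrightarrow\quad w\equiv0 .
\end{equation}

\emph{Step 1: a harmonic function on $X$.} Let $\chi$ be a cutoff with bounded gradient and Laplacian, equal to $0$ on $B_2$ and to $1$ outside $B_4$ (see \cite{MN}). For $Z\in V$, the function $h=\Delta(\chi Z)$ is bounded and compactly supported. Since $\dim V=2$, we can choose $Z\neq0$ with $\int h\,d\m=0$. Then
$$P_th(x)=\int\big(H(x,y,t)-H(x,p,t)\big)h(y)\,d\m(y).$$
By (F4) and \eqref{growth}, $|P_th|\leq Ct^{-11/8}e^{-r^2/Ct}$ for $t\geq1$. Also $|P_th|\leq Ce^{-r^2/C}$ for $t\leq1$. Hence $v=\int_0^\infty P_th\,dt$ converges, $\Delta v=-h$, and
\begin{equation}\label{decay}
|v|\leq Cr^{-3/4},\qquad|\nabla v|\leq Cr^{-7/4}\qquad\text{for large }r .
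\end{equation}
The second bound follows from the first by (F1). The complex-valued function $f=\chi Z+v$ is harmonic on $X$.

\emph{Step 2: $f$ is not constant.} Suppose $f\equiv z_0$. Then $|Z|$, extended by zero, is a bounded subharmonic function on $X$, and $|Z|=|z_0|+O(r^{-3/4})$. So $w=|z_0|-|Z|$ is nonnegative by the maximum principle, and vanishes by \eqref{vanish}. Since $|Z|=0$ on $B_1$, we get $z_0=0$ and $Z=0$, a contradiction.

\emph{Step 3: $|\nabla f|$ is constant.} Monotonicity says that $g_Z(R,\infty)=g_Z(R,2R)$. With \eqref{decay}, this shows that $L=\|\nabla f\|_{L^\infty}$ is finite and that, for large $R$,
$$L\leq\esssup_{B_{2R}}|\nabla f|+CR^{-7/4}.$$
Apply \eqref{vanish} to $w=L^2-|\nabla f|^2$. We find $|\nabla f|\equiv L$, and $L>0$ by Step 2. By (F1), the real and imaginary parts of $f$ have vanishing Hessian. So one of them has gradient of constant nonzero length, and $X\cong\R\times X'$ by (F5).

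\emph{Step 4: the second line.} If $\R\times X_i'\to\R^2$, then $X_i'\to\R$. So by taking $\epsilon_1$ small, we can make $s^{-1}X'$ as close to $\R$ as we wish, for all $s\geq1$.

We now argue as in \cite[Proposition 3.3]{Ye}. Take two points at distance $R$ from the base point of $X'$, on opposite sides, and join them by a minimal geodesic. Its distance $s$ from the base point is at most $R/100$. If $s\geq1$, then $s^{-1}X'$ contains a segment of length $20$, centered on the unit sphere and missing the open unit ball. This is impossible in a space close to $\R$. So $s<1$, and letting $R\to\infty$ gives a line.

Thus $X'\cong\R\times K$. If $K$ were noncompact, then $X'$ would contain a flat half-plane through its base point, and could not be close to $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Take $\beta_0=1$, and take $\epsilon_1\leq\epsilon_0$ as in Proposition \ref{split}. Let $X_i\to X$. Since $R_i^{-1}X_i\to\R^2$, the closeness assumption holds on a range $1\leq s\leq b_i$ with $b_i/R_i\to\infty$. Lemma \ref{angle} gives angle functions of range $(1,b_i)$. We may assume that they converge both on $X_i$ and on $R_i^{-1}X_i$.

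Fix $\kappa\in(0,1)$. By Lemma \ref{model}, $\R^2$ has a two-dimensional strict space, corresponding to $\nu=\kappa$ and $\nu=\kappa-1$. Apply Lemmas \ref{open} and \ref{max} to $R_i^{-1}X_i$. For large $i$, we obtain a two-dimensional monotone space for $\kappa$ on $B_{s(\kappa)R_i}\subset X_i$, where $s(\kappa)>0$.

By a diagonal argument, there are $\kappa_i\to0$ and $u_i\to\infty$ such that $X_i$ has a two-dimensional monotone space for $\kappa_i$ on $B_{u_i}$. Lemma \ref{closed}, with $a=1$, gives a two-dimensional globally monotone space on $X$ for $\kappa=0$. Proposition \ref{split} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We select a critical scale in the manner of Pan \cite{Pan}. Let $X$ be a space with $R_i^{-1}X\to\R^2$ and $R_i\to\infty$. Put
$$r_i=\inf\{\rho\geq1\mid d_{pGH}(s^{-1}X,\R^2)\leq\epsilon_1\text{ for all }s\in[\rho,R_i]\}.$$
Then $R_i/r_i\to\infty$. By Theorem \ref{stab}, every limit of $r_i^{-1}X$ has the form $\R^2\times K$ with $K$ compact.

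If $r_i$ has a bounded subsequence, one such limit is a rescaling of $X$, so $X$ splits. For a manifold, the splitting is a Riemannian product by \cite{CG}. Otherwise $r_i\to\infty$, and $d_{pGH}(r_i^{-1}X,\R^2)=\epsilon_1$ by continuity in the scale. The limit is then an asymptotic cone different from $\R^2$, so $K$ is not a point.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{secB}

We first treat the equality case of the maximum principle in Lemma \ref{max}.

\begin{prop}\label{rigid}
Let $Y$ be a space with an angle function of range $(0,\infty)$, and let $\kappa\in(0,1)\setminus\{\frac12\}$. Suppose that, for this $\kappa$, $Y$ has a globally monotone space $V$ of dimension $\ell\geq1$, but no strict space of dimension $\ell$. Then $Y$ is $C_\kappa$ or $C_{1-\kappa}$.
\end{prop}

\begin{proof}
Let $L\geq2$. The restriction of $V$ to $B_{2L}$ has dimension $\ell$, so it is not strict. Hence some $Z\in V\setminus\{0\}$ satisfies
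$$g_Z(L,2L)\geq g_Z(1/L,L)=g_Z(1/L,\infty).$$
By the strong maximum principle and (P1), $|\nabla Z|$ is constant on $\{r>2/L\}$. The unit vectors of $V$ with this property form a nonempty compact set, which decreases as $L$ grows. So there is $Z\neq0$ with $|\nabla Z|$ constant on $Y\setminus\{p\}$. The constant is nonzero, because the monodromy is nontrivial.

By (F1), the real and imaginary parts of each branch have vanishing Hessian. So the Gram matrix of their gradients is constant. Continuing along a loop of degree one, we see that this matrix is invariant under rotation by $2\pi\kappa$. Since $\kappa\neq\frac12$, it is scalar. We scale $Z$ to make it the identity.

Let $x\neq p$ and $\rho=c_0\beta_0r(x)/4$. By (P2) and (F5), $B_\rho(x)$ is a ball in a product $\R^2\times W$, and a branch of $Z$ is the projection to $\R^2$. Let $W_x$ be the fiber of this projection through $x$. It lies in $B_{\rho/4}(x)$: otherwise it would contain a segment of length $\rho/4$ starting at $x$, and $B_\rho(x)$ would contain a cube excluded by (P2).

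So $W_x$ is compact, and the product structure shows that $W_y$ is isometric to $W_x$ for $y$ near $x$. Thus $\operatorname{diam}W_x$ is constant on the connected set $Y\setminus\{p\}$. It tends to $0$ as $x\to p$, so each $W_x$ is a point. Therefore $Y\setminus\{p\}$ is a flat surface, and the branches of $Z$ are local isometries to $\mathbb C$.

Continue $Z$ along a minimal geodesic from $x$ to $p$. The image is a straight segment of length $r(x)$, which ends at $0$ by Lemma \ref{vertex}. Hence $|Z|=r$, and the metric is $dr^2+r^2(d\arg Z)^2$. The function $r$ is a proper submersion from the connected surface $Y\setminus\{p\}$ onto $(0,\infty)$. So $Y$ is a cone over a circle, of some length $2\pi\beta'$. The monodromy gives $\beta'\equiv\pm\kappa\pmod1$. Finally $\beta'\leq1$, since a cone of larger angle contains a line and does not split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
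We begin with an observation used in both parts. Suppose that a space $X$ has an angle function of range $(1,\infty)$. Let $\Omega$ be the set of its asymptotic cones, each equipped with a limit measure and a limit angle function. We claim:

\begin{itemize}
\item[$(*)$] If some $Y\in\Omega$ has an $\ell$-dimensional strict space for $\kappa\notin\Z$, then $X$ and every $Y'\in\Omega$ have an $\ell$-dimensional globally monotone space for $\kappa$.
\end{itemize}

Indeed, by Lemmas \ref{open} and \ref{max}, $X$ has $\ell$-dimensional monotone spaces on arbitrarily large balls. Apply Lemma \ref{closed} first to the constant sequence $X$, and then to a sequence of rescalings converging to $Y'$.

\emph{Proof under (2).} As above, every cone has angle at most $2\pi$. Suppose that some cone has angle $2\pi$, or is based at a point other than its vertex. Its tangent cone at the base point is $\R^2$, which is then an asymptotic cone of $X$. The second alternative in Theorem \ref{A} is excluded by (2). So $X$ splits, and its only cone is $\R^2$.

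Otherwise every asymptotic cone is some $C_\beta$. By compactness the values of $\beta$ have a positive lower bound $\beta_0$, since a half-line is not among the cones. After rescaling $X$, Lemma \ref{angle} gives an angle function of range $(1,\infty)$. If $C_{\beta_1}$ and $C_{\beta_2}$ both occur with $\beta_1<\beta_2$, choose $\kappa\in(\beta_1,\beta_2)$. Then
$$\#\{\nu\in\kappa+\Z\mid|\nu|<\beta_2\}>\#\{\nu\in\kappa+\Z\mid|\nu|\leq\beta_1\}.$$
This contradicts $(*)$ and Lemma \ref{model}.

\emph{Proof under (1).} Take $\beta_0=\beta$ and $2\epsilon\leq\min\{\epsilon_0,\epsilon_1\}$. After rescaling, $s^{-1}X$ is within $2\epsilon$ of $C_\beta$ for all $s\geq1$, and $X$ has an angle function of range $(1,\infty)$. Choose $\ell,\kappa_0,\kappa_1$ as follows:
$$\begin{array}{lll}
\ell=1,& 0<\kappa_0<\beta<\kappa_1<\frac12,&\text{if }\beta<\frac12;\\[2pt]
\ell=2,& \frac12<\kappa_0<\beta<\kappa_1<1,&\text{if }\frac12<\beta<1;\\[2pt]
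\ell=2,& \kappa_0=\frac34,\quad\kappa_1=1,&\text{if }\beta=1.
\end{array}$$
If $\epsilon$ is small, every $Y\in\Omega$ has an $\ell$-dimensional strict space for $\kappa_0$. If also $\beta<1$, then no $Y\in\Omega$ has an $\ell$-dimensional globally monotone space for $\kappa_1$. Indeed, counterexamples with $\epsilon\to0$ would converge to $C_\beta$, and would contradict Lemma \ref{model} by Lemma \ref{open} or Lemma \ref{closed} respectively.

Let $S$ be the set of $\kappa\in[\kappa_0,\kappa_1)$ for which some $Y\in\Omega$ has an $\ell$-dimensional strict space. It contains $\kappa_0$. It is relatively open, by Lemma \ref{open} applied to a constant sequence of spaces. Put $\kappa^*=\sup S$. By $(*)$ and Lemma \ref{closed}, $X$ and every $Y\in\Omega$ have an $\ell$-dimensional globally monotone space for $\kappa^*$.

If $\kappa^*=\kappa_1$, then necessarily $\beta=\kappa^*=1$. Proposition \ref{split} applies to $X$, and $\R^2$ is its only asymptotic cone.

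If $\kappa^*<\kappa_1$, then $\kappa^*\notin S$ by openness. By Proposition \ref{rigid}, every asymptotic cone is $C_{\kappa^*}$ or $C_{1-\kappa^*}$. The set of asymptotic cones is the limit set of the precompact continuous curve $s\mapsto s^{-1}X$, so it is connected. Hence only one of the two cones occurs.
\end{proof}

\section{Volume growth and linear growth harmonic functions}\label{secC}

We return to a smooth manifold $M$. Write $w_R$ for the average of a function $w$ over $B_R$. Li \cite{Li} proved that $w_R\to\sup w$ if $w$ is bounded and subharmonic. We need to know, in addition, that the mean oscillations are summable.

\begin{lem}\label{dini}
If $w$ is bounded and subharmonic on $M$, then
$$\sum_{j\geq0}\frac1{\V(B_{2^j})}\int_{B_{2^j}}|w-w_{2^j}|<\infty .$$
\end{lem}

\begin{proof}
The function $q(t)=P_tw(p)$ is bounded and nondecreasing. Put
$$t_j=4^j,\qquad h_j=P_{3t_j}w-w\geq0,\qquad e_j=P_{4t_j}h_j(p)=q(7t_j)-q(4t_j).$$
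The intervals $[4t_j,7t_j]$ are disjoint, so $\sum e_j<\infty$. We have $0\leq P_{t_j}w-w\leq h_j$. Thus the lower bound in (F4) shows that the average of $|P_{t_j}w-w|$ over $B_{2^j}$ is at most $Ce_j$.

For $x\in B_{2^i}$, (F4) also gives $|\nabla_xH(x,y,t_i)|\leq C2^{-i}H(p,y,4t_i)$. Now $P_{t_{i+1}}w-P_{t_i}w=P_{t_i}h_i$, and $\nabla P_tw\to0$ as $t\to\infty$. Therefore
$$|\nabla P_{t_j}w|\leq C\sum_{i\geq j}2^{-i}e_i\qquad\text{on }B_{2^j}.$$
So the $j$-th term of the series in the lemma is at most $C\sum_{i\geq j}2^{j-i}e_i$, which is summable in $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Cheeger--Colding--Minicozzi \cite{CCM}, the assumption on harmonic functions implies that $M$ is $k$-Euclidean at infinity. By Theorem \ref{ye}(1), its only asymptotic cone is $\R^k$. The limit measure is a multiple of Lebesgue measure \cite[Proposition 1.35]{CC}.

Let $F=(f_1,\dots,f_k)$ consist of linearly independent harmonic functions of linear growth vanishing at $p$. Put $G_{ab}=\langle\nabla f_a,\nabla f_b\rangle$. For each $e\in\R^k$, the function $|\nabla\langle F,e\rangle|^2$ is bounded and subharmonic. By Li's theorem, after a linear change of $F$ we have $G\leq I$ and $G_R\to I$. By (F3), every limit of $R^{-1}F$ on $R^{-1}M$ is then a linear isometry of $\R^k$. In particular, $|F|/r\to1$ at infinity.

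Fix a smooth radial function $\psi\geq0$ on $\R^k$, supported in the unit ball, with $\psi(0)>0$ and integral $1$. For a positive definite matrix $Q$, put
$$\psi_{Q,R}(y)=R^{-k}(\det Q)^{-1/2}\,\psi(Q^{-1/2}y/R).$$
The function $\psi_{I,2}-\psi_{I,1}$ is radial and has integral zero. So it equals $\Delta\phi$ for a smooth radial $\phi$ supported in the ball of radius $2$. With $\phi_{Q,R}(y)=R^{2-k}(\det Q)^{-1/2}\phi(Q^{-1/2}y/R)$, we get
$$\psi_{Q,2R}-\psi_{Q,R}=\sum_{a,b}Q_{ab}\,\partial_a\partial_b\phi_{Q,R}.$$
On the other hand, $F$ is proper and harmonic, so
$$0=\int_M\Delta(\phi_{Q,R}\circ F)=\int_M\sum_{a,b}G_{ab}\,(\partial_a\partial_b\phi_{Q,R})\circ F .$$
Subtracting, we find for $Q$ near $I$ and $R$ large that
\begin{equation}\label{step}
\Big|\int_M(\psi_{Q,2R}-\psi_{Q,R})\circ F\Big|\leq CR^{-k}\int_{B_{8R}}|G-Q| .
\end{equation}

Let $Q_j$ be the average of $G$ over $B_{2^{j+3}}$, and let $\eta_j$ be the average of $|G-Q_j|$ over the same ball. By Lemma \ref{dini} and polarization, $\sum\eta_j<\infty$. By volume doubling, $|Q_{j+1}-Q_j|\leq C\eta_{j+1}$. Put
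$$v_j=\int_M\psi_{Q_j,2^j}\circ F .$$
Measured convergence to $\R^k$ gives $\omega_k2^{jk}v_j/\V(B_{2^j})\to1$, where $\omega_k$ is the volume of the unit ball in $\R^k$. Use \eqref{step} to change the radius from $2^j$ to $2^{j+1}$, and then change the matrix from $Q_j$ to $Q_{j+1}$. For large $j$ we obtain
$$|v_{j+1}-v_j|\leq C(\eta_j+\eta_{j+1})\,v_j .$$
Hence $v_j$ converges to some $v\in(0,\infty)$. Finally, $\V(B_{\lambda R})/\V(B_R)\to\lambda^k$ uniformly for $\lambda\in[1,2]$. So $R^{-k}\V(B_R)\to\omega_kv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By assumption, there are $C_0$ and a map $\Phi:M\to\R^3$ with $\Phi(p)=0$, which changes distances by at most $C_0$ and has $C_0$-dense image. In particular $\R^3$ is the only asymptotic cone, and $\IV(M)=3$ by Theorem \ref{ye}(1).

For a unit vector $e\in\R^3$, choose $q_t\in M$ with $|\Phi(q_t)-te|\leq C_0$. Let $b_e$ be a subsequential limit of $d(\cdot,q_t)-d(p,q_t)$ as $t\to\infty$. It is $1$-Lipschitz, and $b_e+\langle\Phi,e\rangle$ is bounded. As in \cite{CG}, Laplacian comparison shows that $b_e$ is superharmonic. Since $-b_e\leq b_{-e}+C$, the functions $P_t(-b_e)$ increase with $t$ and stay below $b_{-e}+C$. They are $1$-Lipschitz because $\Ric\geq0$. Their limit $f_e$ is a $1$-Lipschitz harmonic function, and $f_e-\langle\Phi,e\rangle$ is bounded.

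As $e$ runs over a basis, the functions $f_e$ are independent modulo constants. So Theorem \ref{C} gives $\V(B_R)\leq CR^3$ for $R\geq1$.

Suppose that the superharmonic function $1-|\nabla f_e|^2\geq0$ is not identically zero. By Lemma \ref{green}, there is $c>0$ with $|\nabla f_e|\leq1-c/r$ for large $r$. Integrating along a minimal geodesic from $p$ to $q_t$, we get
$$f_e(q_t)\leq d(p,q_t)-c\log d(p,q_t)+C .$$
This is impossible for large $t$, since $f_e(q_t)$ and $d(p,q_t)$ both equal $t+O(1)$.

Hence $|\nabla f_e|\equiv1$, and $\nabla f_e$ is parallel by the Bochner formula. We thus have three independent parallel gradient fields, so $M\cong\R^3\times N$. The factor $N$ is compact because the asymptotic cone of $M$ is $\R^3$.
\end{proof}

\end{document}
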